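\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\claimqed}{\hfill$\blacksquare$\smallskip}

\title{Ore-degree conditions for matchings in hypergraphs\\ of arbitrary uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Ore-degree $\sigma_k(H)$ of a $k$-uniform hypergraph $H$ is the least degree sum of a $k$-set that is not an edge. Guo, Kan, Lu and Yuan found the Ore-degree that forces $s$ disjoint edges when the order $n$ exceeds an unspecified function of $k$. We show that this function can be taken linear whenever $n\ge(1+\eps)ks$. That is, there is $C=C(\eps)$ such that, for all $k\ge3$ and $n\ge\max\{(1+\eps)ks,Ck\}$, the condition
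\[
\sigma_k(H)>k\left(\binom{n-1}{k-1}-\binom{n-s}{k-1}\right)
\]
forces a matching of size $s$. Balogh, Palmer and Raeisi conjectured that $n>2ks$ always suffices. We prove this for every $s$ once $k$ exceeds an absolute constant, so that only finitely many triples $(n,k,s)$ remain. We also show that $n\ge36k(s-1)$ suffices without exception. The same argument gives the Erd\H os Matching Conjecture for $n\ge\max\{(1+\eps)ks,Ck\}$.
\end{abstract}

\section{Introduction}
A \emph{$k$-graph} $H$ consists of a finite vertex set $V(H)$ and a set $E(H)\subseteq\binom{V(H)}k$ of edges. The other $k$-sets are its \emph{non-edges}. We write $e(H)$ and $\bar e(H)$ for the numbers of edges and non-edges, $d_H(v)$ for the degree of $v$, and $\delta_1(H)$ for the minimum degree. The \emph{matching number} $\nu(H)$ is the largest number of pairwise disjoint edges. If $H$ is not complete, its \emph{Ore-degree} $\sigma_k(H)$ is the minimum of $\sum_{v\in e}d_H(v)$ over all non-edges $e$. Put
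\[
D(n,k,s)=\binom{n-1}{k-1}-\binom{n-s}{k-1}.
\]

The basic question on matchings in $k$-graphs is due to Erd\H os.

\begin{conjecture}[Erd\H os Matching Conjecture, \cite{Erdos}]\label{conj:EMC}
If $n\ge ks$ and $H$ is an $n$-vertex $k$-graph with $\nu(H)<s$, then
\[
e(H)\le\max\left\{\binom nk-\binom{n-s+1}k,\binom{ks-1}k\right\}.
\]
\end{conjecture}

Frankl~\cite{Frankl} proved it for $n\ge(2s-1)k-s+1$. Frankl and Kupavskii~\cite{FK} proved it for $n\ge(5k-2)(s-1)/3$ when $s$ exceeds an absolute constant. When $s$ is large in terms of $k$, Cao, Liu and Zhang~\cite{CLZ} reached $n\ge(k+1)(s-1)$, and Chi, Sun and Wang~\cite{CSW} settled all $n\ge ks$. (A full proof is claimed in~\cite{Mishra}. The later papers \cite{CLZ,CSW} treat the conjecture as open, and we do not use that claim.)

Degree versions go back to Bollob\'as, Daykin and Erd\H os~\cite{BDE}. Huang and Zhao~\cite{HZ} showed that $\delta_1(H)>D(n,k,s)$ implies $\nu(H)\ge s$ for $n\ge3k^2s$. Balogh, Palmer and Raeisi obtained the analogue for the Ore-degree, and predicted a range linear in $k$.

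\begin{theorem}[Balogh--Palmer--Raeisi, \cite{BPR}]\label{thm:BPR}
Let $k\ge3$, $s\ge2$ and $n\ge3k^2(s-1)$. Every $n$-vertex $k$-graph $H$ with $\sigma_k(H)>kD(n,k,s)$ has $\nu(H)\ge s$.
\end{theorem}

\begin{conjecture}[Balogh--Palmer--Raeisi, \cite{BPR}]\label{conj:BPR}
Theorem~\ref{thm:BPR} remains true for all $n>2ks$.
\end{conjecture}

Zhang, Cao and Lu~\cite{ZCL} treated $n\ge3ks$ with $s$ large. For fixed $k$ and large $n$, the exact threshold is now known.

\begin{theorem}[Guo--Kan--Lu--Yuan, \cite{GKLY}]\label{thm:GKLY}
For each $k\ge3$ there is $n_0(k)$ with the following property. Let $s\ge1$, $n\ge\max\{ks,n_0(k)\}$ and $c=n-ks+1$. Every $n$-vertex $k$-graph $H$ with
$\sigma_k(H)>\max\{kD(n,k,s),(k-c)\binom{ks-2}{k-1}\}$ has $\nu(H)\ge s$.
\end{theorem}

Wei and Xu~\cite{WX} obtained a closely related result for fixed $k$, and also proved Conjecture~\ref{conj:BPR} for $k=3$.

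The proof of Theorem~\ref{thm:GKLY} rests on regularity and compactness, and gives no bound on $n_0(k)$. It therefore says nothing when $k$ grows with $n$ at a prescribed rate, and it leaves infinitely many cases of Conjecture~\ref{conj:BPR} open. Our main result replaces $n_0(k)$ by a linear function, provided that the matching misses a fixed proportion of the vertices.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $C=C(\eps)$ such that the following holds for all $k\ge3$, $s\ge1$ and
\[
n\ge\max\{(1+\eps)ks,\ Ck\}.
\]
Every $n$-vertex $k$-graph $H$ with $\sigma_k(H)>kD(n,k,s)$ has $\nu(H)\ge s$.
\end{theorem}

The degree bound is sharp, since the $k$-sets meeting a fixed $(s-1)$-set form a $k$-graph with matching number $s-1$ and Ore-degree $kD(n,k,s)$. As $n\ge ks$ is necessary, the factor $1+\eps$ is asymptotically optimal, and $Ck$ has the least possible order in $k$.

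We also treat the case in which $n/k$ is bounded.

\begin{theorem}\label{thm:alls}
There is an absolute constant $k_0$ with the following property. Let $k\ge3$ and $s\ge2$, and suppose that
\begin{itemize}
\item[(i)] $k\ge k_0$ and $n\ge2ks$, or
\item[(ii)] $n\ge36k(s-1)$.
\end{itemize}
Then every $n$-vertex $k$-graph $H$ with $\sigma_k(H)>kD(n,k,s)$ has $\nu(H)\ge s$.
\end{theorem}

Using (i) for $k\ge k_0$ and Theorem~\ref{thm:GKLY} for each $k<k_0$, we get the following.

\begin{corollary}\label{cor:finite}
Conjecture~\ref{conj:BPR} holds whenever $n$ exceeds an absolute constant. In particular, it holds for all but finitely many triples $(n,k,s)$.
\end{corollary}

Since $\sigma_k(H)\ge k\delta_1(H)$, these results also apply under the condition $\delta_1(H)>D(n,k,s)$. Thus the range of Huang and Zhao becomes linear in $k$ as well. Our proof also lowers the coefficient $5/3$ of Frankl and Kupavskii to $1+\eps$, with a threshold on $s$ that is still independent of $k$.

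\begin{theorem}\label{thm:EMC}
For every $\eps>0$ there is $C=C(\eps)$ such that Conjecture~\ref{conj:EMC} holds for all $k\ge3$, $s\ge1$ and $n\ge\max\{(1+\eps)ks,Ck\}$.
\end{theorem}

We do not improve $n_0(k)$ in the range $ks\le n<(1+\eps)ks$. We also do not compute $C$ or $k_0$, and we do not settle the finitely many cases left by Corollary~\ref{cor:finite}.

\medskip
\noindent\textbf{Proof strategy.}
Bounded $k$ is covered by earlier work, so we let $k\to\infty$. We first bound the biased measure of a family without $s$ disjoint members, uniformly in the size of the ground set (Section~\ref{sec:measure}). As in \cite{AFHRRS,CLZ}, a fractional cover reduces this to a tail inequality. The regularity lemma is replaced by a rounding argument for shifted families whose error does not depend on the sizes of the sets.

Next we show that, in a counterexample, almost all edges meet some $(s-1)$-set $T$ (Section~\ref{sec:nonextremal}). The idea of deriving stability by comparing the up-closure at two densities was used for this problem by Ellis, Keller and Lifshitz~\cite{EKL}, and by Keevash and Long~\cite{KL}. We give a short argument that is uniform in $s$.

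Finally, we show that the edges avoiding $T$ force at least twice as many non-edges meeting $T$ (Section~\ref{sec:extremal}). Averaging then produces a non-edge of small degree sum. The theorems are deduced in Section~\ref{sec:proof}.

\smallskip
Throughout, $[n]=\{1,\dots,n\}$, $m=s-1$ and $N=n-m$. The subgraph induced by $V(H)\setminus T$ is denoted by $H-T$. A vertex set is \emph{independent} if it contains no edge. We write $(x)_i=x(x-1)\cdots(x-i+1)$.

\section{Preliminaries}\label{sec:prelim}
Our probabilistic input is the sharp form of Feige's inequality, in the formulation of \cite[Theorem 2.5]{CLZ}.

\begin{theorem}[Fu--Han--Wang--Yan--Zhang--Zhou, \cite{Fu}]\label{thm:tail}
Let $Y_1,\dots,Y_\ell$ be independent nonnegative random variables of mean at most $1$, and let $\theta\ge\ell+1$. Then $\Prob(Y_1+\dots+Y_\ell\ge\theta)\le1-(1-1/\theta)^\ell$.
\end{theorem}

We use three known results on matchings.

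\begin{theorem}[Frankl, \cite{Frankl}]\label{thm:Frankl}
If $n\ge(2m+1)k-m$ and $H$ is an $n$-vertex $k$-graph with $\nu(H)\le m$, then $e(H)\le\binom nk-\binom{n-m}k$.
\end{theorem}

\begin{theorem}[Chi--Sun--Wang, \cite{CSW}]\label{thm:CSW}
For each $k\ge3$ there is $s_0(k)$ such that Conjecture~\ref{conj:EMC} holds for all $s\ge s_0(k)$ and $n\ge ks$.
\end{theorem}

\begin{lemma}[Huang--Loh--Sudakov, \cite{HLS}]\label{lem:HLS}
Let $n\ge(m+1)r$. If each of $\cF_0,\dots,\cF_m\subseteq\binom{[n]}r$ has more than $\frac{mr}n\binom nr$ members, then there are pairwise disjoint sets $A_i\in\cF_i$, $0\le i\le m$.
\end{lemma}

Given $m\ge1$ and a finite set $V$, let $V_t$ be the random subset of $V$ that contains each element independently with probability
\[
p(t)=1-e^{-t/m}\le t/m .
\]
The union of independent copies of $V_t$ and $V_{t'}$ is distributed as $V_{t+t'}$. A given $m$-set is disjoint from $V_t$ with probability $e^{-t}$. The next lemma is \cite[Theorem 2.38]{Grimmett} applied to $V\setminus V_t$.

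\begin{lemma}\label{lem:mono}
If $\mathcal G\subseteq2^V$ is closed under taking subsets, then $\Prob(V_{rt}\in\mathcal G)\le\Prob(V_t\in\mathcal G)^r$ for all $t>0$ and $r\ge1$.
\end{lemma}

\section{Matchings in families of large measure}\label{sec:measure}
The point of the following lemma is that $m_0$ does not depend on $V$.

\begin{lemma}\label{lem:measure}
For all $0<t<1$ and $\eta>0$ there is $m_0=m_0(t,\eta)$ such that the following holds for $m\ge m_0$. If $\cF$ is a family of nonempty subsets of a finite set $V$ with no $m+1$ pairwise disjoint members, then $\Prob(V_t\in\cF)\le1-e^{-t}+\eta$.
\end{lemma}

\begin{proof}
Choose $0<\gamma<\min\{1,\eta/4\}$ with $(1+\gamma)t<1$, and an integer $R\ge2/(\gamma(1-t)^2)$. Let $m$ be large in terms of $t,\gamma,R$. Put $s=m+1$ and $p=p(t)$, and note that $ps\to t$ as $m\to\infty$.

Let $V=[n]$. Shifting preserves the number of members of each size and does not increase the matching number~\cite{Shift}. So we may assume that $\cF$ is shifted: if $\{a_1<\dots<a_r\}\in\cF$ and $1\le b_1<\dots<b_r$ satisfy $b_i\le a_i$ for all $i$, then $\{b_1,\dots,b_r\}\in\cF$.

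Call $A\subseteq[n]$ \emph{typical} if all its elements exceed $\gamma s$ and $|A\cap[x]|\le x/s$ for every integer $x\ge Rs$. The set $V_t$ violates the first condition with probability at most $\gamma sp\le\gamma$. The running averages of independent Bernoulli$(p)$ variables form a reverse martingale. By Doob's inequality, $V_t$ violates the second condition with probability at most
\[
\frac{p/(Rs)}{(1/s-p)^2}=\frac{ps}{R(1-ps)^2}\le\gamma .
\]
Let $\cF'$ consist of the typical members of $\cF$. Then $\Prob(V_t\in\cF)\le\Prob(V_t\in\cF')+2\gamma$, and we may assume that $\cF'\ne\varnothing$.

\smallskip\noindent
\textbf{Claim 1.} \emph{There is $w:[n]\to[0,\infty)$ of total weight at most $(1+\gamma)s$ such that $w(A):=\sum_{v\in A}w(v)\ge1$ for every $A\in\cF'$.}

\smallskip\noindent
\emph{Proof of Claim 1.}
Suppose not. By linear programming duality, there is a random member $A$ of $\cF'$ with $\Prob(v\in A)\le1/((1+\gamma)s)$ for every $v$. Take independent copies $A_1,\dots,A_s$ of $A$, and let $S_x=\sum_i|A_i\cap[x]|$.

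Since the sets are typical, $S_x\le x$ whenever $x\le\gamma s$ or $x\ge Rs$. If $\gamma s<x<Rs$, then every summand of $S_x$ lies in $[0,R]$, and $\E S_x\le x/(1+\gamma)\le x-\gamma^2s/2$. Hoeffding's inequality~\cite{Hoeffding} gives
\[
\Prob(S_x>x)\le\exp\bigl(-\gamma^4s/(2R^2)\bigr)<1/(Rs).
\]
Hence some outcome has $S_x\le x$ for all $x$.

For this outcome, list the pairs $(v,i)$ with $v\in A_i$ in nondecreasing order of $v$. If $(v,i)$ is in position $h$, then $h\le S_v\le v$. Let $A_i'$ be the set of positions of the pairs with second coordinate $i$. Then $A_i'\in\cF$, because $\cF$ is shifted. The sets $A_1',\dots,A_s'$ are pairwise disjoint, a contradiction.
\claimqed

Put $\lambda=(1+\gamma)ts/m$, so that $t<\lambda<\min\{1,t+2\gamma\}$. Write $V_t$ as a union of independent copies $X_1,\dots,X_\ell$ of $V_{t/\ell}$. Then $w(V_t)\le\sum_iw(X_i)$ and $\E w(X_i)\le\lambda/\ell$. For large $\ell$ we have $\ell/\lambda\ge\ell+1$. Theorem~\ref{thm:tail} with $Y_i=\ell w(X_i)/\lambda$ gives
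\[
\Prob(V_t\in\cF')\le\Prob(w(V_t)\ge1)\le1-(1-\lambda/\ell)^\ell .
\]
Letting $\ell\to\infty$, we obtain $\Prob(V_t\in\cF)\le1-e^{-\lambda}+2\gamma\le1-e^{-t}+4\gamma$.
\end{proof}

\section{Non-extremal case}\label{sec:nonextremal}
We now rule out counterexamples that are far from the extremal construction. We work with sequences of hypergraphs and suppress the index. Asymptotic notation refers to the sequence.

\begin{definition}\label{def:adm}
Fix $0<\eps\le1$. A sequence of $n$-vertex $k$-graphs $H$, with integers $m\ge1$, is \emph{admissible} if $k\to\infty$,
\[
(1+\eps)k(m+1)\le n\le6km,\qquad \nu(H)\le m,\qquad \bar e(H)\le(1+o(1))\binom Nk,
\]
and either (a) $m\to\infty$, or (b) $m$ is constant and $n\ge2k(m+1)$.
\end{definition}

Case (b) of the next theorem is essentially \cite[Theorem 4.12]{EKL}. Our proof covers both cases.

\begin{theorem}\label{thm:stab}
In an admissible sequence there are $m$-sets $T\subseteq V(H)$ with $e(H-T)=o\bigl(\binom Nk\bigr)$.
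\end{theorem}

\begin{proof}
Let $V=V(H)$, $g(t)=\Prob(V_t\text{ is independent})$ and $L(t)=-\log g(t)$. By Lemma~\ref{lem:mono}, $L(t)/t$ is nondecreasing in $t$. Define $t_0$ by $p(t_0)=k/n$, so that
\[
1/6\le km/n\le t_0\le km/(n-k)\le1 .
\]
It suffices to prove the theorem along a subsequence of any given subsequence. Thus we may assume that $t_0$ tends to a limit $a\ge1/6$.

For fixed $t>a$, the ratio $p(t)/p(t_0)$ is eventually at least a constant greater than $1$. Since $m=o(n)$ and $k\to\infty$, Chebyshev's inequality gives
\begin{equation}\label{eq:size}
\Prob(|V_t\setminus T|\ge k)=1-o(1)\qquad\text{for every $m$-set $T$.}
\end{equation}

\noindent
\textbf{Claim 2.} \emph{There are constants $a<a_1<a_2<1$ such that $L(t)=t+o(1)$ uniformly on $[a_1,a_2]$.}

\smallskip\noindent
\emph{Proof of Claim 2.}
We first find $a_2\in(a,1)$ with $g(a_2)\ge e^{-a_2}-o(1)$. The family $\cF$ of all sets containing an edge of $H$ has no $m+1$ pairwise disjoint members. In case (a) we have $a=\lim km/n\le1/(1+\eps)$, and any $a_2\in(a,1)$ works by Lemma~\ref{lem:measure}.

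In case (b) we have $p(a)\le1/(2m+2)$. Define $a_2$ by $p(a_2)=2/(4m+3)$, so that $a<a_2<1$ and $p(a_2)<1/(2m+1)$. Apply Theorem~\ref{thm:Frankl} to the members of $\cF$ of each size at most $n/(2m+1)$. This gives
\[
1-g(a_2)\le1-e^{-a_2}+\Prob\bigl(|V_{a_2}|>n/(2m+1)\bigr)=1-e^{-a_2}+o(1).
\]

In both cases $L(a_2)/a_2\le1+o(1)$. Fix any $a_1\in(a,a_2)$. For fixed $t\in(a,a_1)$, \eqref{eq:size} yields
\[
g(t)\le\frac{\bar e(H)}{\binom nk}+o(1)\le\prod_{i=0}^{m-1}\Bigl(1-\frac k{n-i}\Bigr)+o(1)\le e^{-t_0}+o(1).
\]
Hence $L(a_1)/a_1\ge L(t)/t\ge a/t-o(1)$. Letting $t$ decrease to $a$ gives $L(a_1)/a_1\ge1-o(1)$. The claim follows from the monotonicity of $L(t)/t$.
\claimqed

Fix $0<r<1$ with $(1+r)^2a_1\le a_2$. By Claim 2 and the mean value theorem, there is $t\in[a_1,(1+r)a_1]$, depending on $H$, with $L'(t)=1+o(1)$. From now on write $p=p(t)$ and $g=g(t)$. For $v\in V$, let
\[
z_v=\Prob(V_t\cup\{v\}\text{ is not independent}\mid V_t\text{ is independent}).
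\]
Let $I_v$ be the probability that $V_t\setminus\{v\}$ is independent and $V_t\cup\{v\}$ is not. Then $z_v=(1-p)I_v/g$. Russo's formula gives $dg/dp=-\sum_vI_v$, and $p'(t)=(1-p)/m$. Therefore
\begin{equation}\label{eq:first}
\sum_vz_v=mL'(t)=(1+o(1))m .
\end{equation}

\noindent
\textbf{Claim 3.} \emph{$\sum_vz_v^2\ge(1-o(1))m$.}

\smallskip\noindent
\emph{Proof of Claim 3.}
Fix $0<\gamma<1$. Write $V_t=X\cup X'$, where $X$ and $X'$ are independent copies of $V_{\gamma t}$ and $V_{(1-\gamma)t}$. Let $f$ be the indicator that $V_t$ contains no edge, and let $\phi=\E(f\mid X)$. Thus $\E\phi=g$.

For each value of $X$, apply Lemma~\ref{lem:mono} to the family of sets $Y$ such that $X\cup Y$ contains no edge. Together with H\"older's inequality, this gives
\[
g\bigl(\gamma t+(1+r)(1-\gamma)t\bigr)\le\E\phi^{1+r}\le(\E\phi)^{1-r}(\E\phi^2)^r
=g^{1+r}\Bigl(1+\frac{\Var\phi}{g^2}\Bigr)^r .
\]
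The argument on the left equals $(1+r)t-r\gamma t$ and lies in $[a_1,a_2]$. Taking logarithms and using Claim 2, we get
\begin{equation}\label{eq:varlow}
\Var\phi/g^2\ge\gamma t-o(1).
\end{equation}

For an upper bound, expand $f=\sum_{S\subseteq V}\hat f(S)\prod_{v\in S}\chi_v$, where $\chi_v=(\mathbf 1_{v\in V_t}-p)/\sqrt{p(1-p)}$. We have $\sum_S\hat f(S)^2=g$ and
\[
\hat f(\{v\})^2=p(1-p)I_v^2=g^2(e^{t/m}-1)z_v^2 .
\]
The $\chi_v$ are independent given $X$. The variables $\E(\chi_v\mid X)$ are also independent, with mean $0$ and variance
\[
\kappa=\frac{e^{\gamma t/m}-1}{e^{t/m}-1}\le\gamma .
\]
Hence $\Var\phi=\sum_{S\ne\varnothing}\kappa^{|S|}\hat f(S)^2$. By \eqref{eq:first} and $g\ge e^{-1}-o(1)$,
\[
\frac{\Var\phi}{g^2}\le(e^{\gamma t/m}-1)\sum_vz_v^2+\frac{\gamma^2}g\le\frac{\gamma t}m\sum_vz_v^2+O(\gamma^2),
\]
with an absolute implied constant. Compare this with \eqref{eq:varlow} and use $t\ge1/6$. We obtain $\liminf\frac1m\sum_vz_v^2\ge1-O(\gamma)$. Since $\gamma$ was arbitrary, the claim follows.
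\claimqed

By \eqref{eq:first} and Claim 3, $\sum_vz_v(1-z_v)=o(m)$. So the set $T_0=\{v:z_v\ge1/2\}$ satisfies $\sum_v|z_v-\mathbf 1_{v\in T_0}|=o(m)$, and $|T_0|=m+o(m)$. Adding or deleting $o(m)$ vertices, we obtain an $m$-set $T$ with $\sum_{v\in T}(1-z_v)=o(m)$.

The probability that $V_t$ is independent and meets $T$ is at most $\sum_{v\in T}pg(1-z_v)=o(1)$. Therefore
\[
e^{-t}\,\Prob(V_t\setminus T\text{ is independent})\ge g-o(1)=e^{-t}-o(1).
\]
Thus $V_t\setminus T$ contains an edge with probability $o(1)$. Since $t\ge a_1$, \eqref{eq:size} shows that this probability is at least $(1-o(1))e(H-T)/\binom Nk$. The theorem follows.
\end{proof}

\section{Extremal case}\label{sec:extremal}
For an $m$-set $T\subseteq V(H)$, let $b(T)$ be the number of non-edges with exactly one vertex in $T$, and let
\[
\Delta(T)=\max_{v\notin T}d_{H-T}(v)\Big/\binom{N-1}{k-1}.
\]
Call $T$ \emph{optimal} if it minimizes $e(H-T)$ among all $m$-sets. We first reduce the Ore-degree problem to a comparison of $e(H-T)$ with $b(T)$.

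\begin{lemma}\label{lem:ore}
Let $H$ be a $k$-graph on $n\ge k(m+1)$ vertices, and let $T$ be an $m$-set with $\Delta(T)\le\delta<1$. If $e(H-T)\le(1-\delta)(1-1/k)b(T)$, then $\sigma_k(H)\le kD(n,k,m+1)$.
\end{lemma}

\begin{proof}
Put $F=H-T$ and $D=D(n,k,m+1)$. For $v\notin T$, let $b_v$ count the non-edges that contain $v$ and exactly one vertex of $T$. Exactly $D$ of the $k$-sets containing $v$ meet $T$, so $d_H(v)-D\le d_F(v)-b_v$. Also $\sum_{v\notin T}b_v=(k-1)b(T)$. Summing over the non-edges $e$ of $F$, we get
\begin{align*}
\sum_e\sum_{v\in e}(d_H(v)-D)&\le\sum_{v\notin T}\left(\binom{N-1}{k-1}-d_F(v)\right)(d_F(v)-b_v)\\
&\le\binom{N-1}{k-1}\bigl(ke(F)-(1-\delta)(k-1)b(T)\bigr)\le0 .
\end{align*}
Since $\delta<1$, $F$ has a non-edge. So one of its non-edges has degree sum at most $kD$ in $H$.
\end{proof}

The comparison comes from an expansion property of hypergraphs without vertices of large degree. The fourth-moment step below is in the spirit of global hypercontractivity~\cite{KLLM}.

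\begin{lemma}\label{lem:expand}
Let $2k\le K\le N$ and $0\le\delta\le1$. Let $F$ be an $N$-vertex $k$-graph with $\alpha\binom Nk$ edges and all degrees at most $\delta\binom{N-1}{k-1}$. If a uniformly random $K$-set contains an edge with probability $\pi$, then
\[
\alpha\le\bigl(\sqrt\delta+k/K\bigr)^2\pi .
\]
\end{lemma}

\begin{proof}
We have $\alpha\le\delta$, and we may assume that $\alpha>0$. Give $\binom{V(F)}k$ the uniform probability measure, and let $f$ be the indicator of $E(F)$. Put $u_v=d_F(v)/\binom{N-1}{k-1}-\alpha$, so that $|u_v|\le\delta$ and $\sum_vu_v=0$. Let $U(e)=\sum_{v\in e}u_v$, and define $\omega\ge0$ by
\[
\omega\alpha=\frac kN\sum_vu_v^2=\E(fU).
\]
By \cite[Theorem 4]{Hoeffding}, $\E U^4$ is at most the corresponding moment for sampling with replacement. Hence $\E U^4\le\delta^2\omega\alpha+3(\omega\alpha)^2$. H\"older's inequality gives $(\omega\alpha)^4\le\alpha^3\E U^4$, and so $\omega^3\le\delta^2+3\delta\omega$. If $\omega>2\sqrt\delta$, then $\omega^3>4\delta\omega>3\delta\omega+\delta^2$. Therefore $\omega\le2\sqrt\delta$.

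Let $f=f_0+\dots+f_k$ be the orthogonal decomposition into the eigenspaces of the Johnson scheme. Here $f_0=\alpha$. The part $f_1$ is the projection onto the linear functions of mean zero, which gives
\[
f_1=\frac{N-1}{N-k}U,\qquad \E f_1^2=\frac{N-1}{N-k}\omega\alpha .
\]
Consider the Markov operator $P$ that moves from a $k$-set to a random $K$-superset, and then to a random $k$-subset of that set. It commutes with all vertex permutations, so it acts as a scalar $\lambda_i$ on the $i$th eigenspace. This space contains $\prod_{j=1}^i(\mathbf 1_{x_j\in e}-\mathbf 1_{y_j\in e})$ for any $2i$ distinct vertices $x_j,y_j$. Evaluating $P$ on this function gives
\[
\lambda_i=\frac{(k)_i\,(N-K)_i}{(K)_i\,(N-k)_i}\le\Bigl(\frac kK\Bigr)^i .
\]
Since $K\ge2k$, we have $(N-K)(N-1)\le(N-k)^2$. Hence $\lambda_1\E f_1^2\le\omega\alpha k/K$.

Let $h$ be the edge density of the subgraph induced by a uniformly random $K$-set. Then $\E h=\alpha$ and
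\[
\E h^2=\E(f\cdot Pf)=\sum_i\lambda_i\E f_i^2\le\alpha^2+\frac kK\omega\alpha+\frac{k^2}{K^2}\alpha\le\alpha\bigl(\sqrt\delta+k/K\bigr)^2 .
\]
By the Cauchy--Schwarz inequality $\alpha^2\le\pi\E h^2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:local}
Let $H$ be an $n$-vertex $k$-graph with $\nu(H)\le m$, and let $T$ be an $m$-set. If the integers $q\ge1$ and $K\ge2k$ satisfy $qK\le n-km$, then
\[
e(H-T)\le\frac n{kq}\Bigl(\sqrt{\Delta(T)}+\frac kK\Bigr)^2b(T).
\]
\end{lemma}

\begin{proof}
We have $qK+m(k-1)\le N$. Choose uniformly at random a system of pairwise disjoint subsets of $V(H)\setminus T$, consisting of $K$-sets $Q_1,\dots,Q_q$ and $(k-1)$-sets $A_v$ for $v\in T$. Since $\nu(H)\le m$, the number of $Q_i$ that contain an edge is at most the number of $v\in T$ with $A_v\cup\{v\}\notin E(H)$. Taking expectations gives $q\pi\le b(T)/\binom N{k-1}$, where $\pi$ is the probability that $Q_1$ contains an edge. Now apply Lemma~\ref{lem:expand} to $H-T$ with $\delta=\Delta(T)$, and use $\binom Nk\le\frac nk\binom N{k-1}$.
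\end{proof}

It remains to bound $\Delta(T)$. The use of a random matching together with the spectrum of the Kneser graph follows Frankl and Kupavskii~\cite{FK}.

\begin{lemma}\label{lem:degree}
Let $H$ be a $k$-graph on $n\ge k(m+1)$ vertices with $\nu(H)\le m$, and let $T$ be optimal. Then $\Delta(T)\le km/n$. In an admissible sequence, $\Delta(T)=o(1)$.
\end{lemma}

\begin{proof}
Let $w$ have maximum degree in $H-T$. Put $T'=T\cup\{w\}$ and $W=V(H)\setminus T'$. For $v\in T'$, let
\[
\cF_v=\Bigl\{A\in\binom W{k-1}:A\cup\{v\}\in E(H)\Bigr\},\qquad \beta_v=|\cF_v|\Big/\binom{N-1}{k-1}.
\]
Replacing $v\in T$ by $w$ changes $e(H-T)$ by $|\cF_v|-|\cF_w|$. As $T$ is optimal, $\beta_v\ge\beta_w=\Delta(T)$ for all $v\in T'$. The $m+1$ families $\cF_v$ have no pairwise disjoint representatives, because $\nu(H)\le m$. Lemma~\ref{lem:HLS} therefore gives $\Delta(T)\le m(k-1)/(N-1)\le km/n$.

Now take an admissible sequence, and suppose that $\Delta(T)\ge\delta$ along a subsequence, for a constant $\delta>0$. By Theorem~\ref{thm:stab},
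\[
b(T)\le\bar e(H)-\binom Nk+e(H-T)=o\left(\binom Nk\right).
\]
Since $N/k\le6m$, it follows that
\begin{equation}\label{eq:missing}
\sum_{v\in T}(1-\beta_v)\le b(T)\Big/\binom{N-1}{k-1}=o(m).
\end{equation}

Put $\ell=\lfloor n/k\rfloor$. Then $\ell-m\ge\eps m$ and $\ell(k-1)\le|W|$. Choose pairwise disjoint $(k-1)$-sets $A_1,\dots,A_\ell\subseteq W$ uniformly at random. Form a bipartite graph $\Gamma$ by joining $v\in T'$ to $i\in[\ell]$ when $A_i\in\cF_v$. No matching of $\Gamma$ covers $T'$.

The nontrivial normalized eigenvalues of the Kneser graph on $\binom W{k-1}$ have absolute value at most $(k-1)/(|W|-k+1)\le1/(\ell-1)$; see~\cite{Lovasz}. So, for $i\ne j$, the events $A_i\in\cF_v$ and $A_j\in\cF_v$ have covariance at most $\beta_v(1-\beta_v)/(\ell-1)$. Hence $\Var d_\Gamma(v)\le2\ell(1-\beta_v)$, while $\E d_\Gamma(v)\ge\delta\ell$. By Chebyshev's inequality and \eqref{eq:missing},
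\[
\sum_{v\in T}\Prob\bigl(d_\Gamma(v)<\delta\ell/2\bigr)\le\frac8{\delta^2\ell}\sum_{v\in T}(1-\beta_v)=o(1).
\]
Since $d_\Gamma(w)\le\ell$, we also have $\Prob(d_\Gamma(w)\ge\delta\ell/2)\ge\delta/2$. By \eqref{eq:missing}, the expected number of nonadjacent pairs in $T\times[\ell]$ is $o(m\ell)$. Thus, with positive probability, every vertex of $T'$ has degree at least $\delta\ell/2$, and fewer than $\eps\delta m\ell/2$ pairs in $T\times[\ell]$ are nonadjacent.

Fix such an outcome. By Hall's theorem, some nonempty $J\subseteq T'$ has at most $|J|-1\le m$ neighbours. Then $|J\cap T|\ge|J|-1\ge\delta\ell/2$, and each vertex of $J\cap T$ has at least $\ell-m\ge\eps m$ non-neighbours. This gives at least $\eps\delta m\ell/2$ nonadjacent pairs in $T\times[\ell]$, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:alls} and \ref{thm:EMC}}\label{sec:proof}
We first combine the lemmas of Section~\ref{sec:extremal}.

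\begin{theorem}\label{thm:key}
All but finitely many members of an admissible sequence satisfy
\[
\sigma_k(H)\le kD(n,k,m+1)\qquad\text{and}\qquad\bar e(H)\ge\binom Nk .
\]
\end{theorem}

\begin{proof}
Let $T$ be optimal, so that $\Delta(T)=o(1)$ by Lemma~\ref{lem:degree}. We apply Lemma~\ref{lem:local} according to the two cases of Definition~\ref{def:adm}.

In case (a), take $R=\lceil9/\eps\rceil$, $K=Rk$ and $q=\lfloor(n-km)/K\rfloor$. Since $n-km\ge\eps n/2$ and $n/k\to\infty$, eventually $q\ge\eps n/(3Rk)$. The coefficient of $b(T)$ in Lemma~\ref{lem:local} is then at most
\[
\frac{3R}\eps\Bigl(\frac1R+o(1)\Bigr)^2\le\frac13+o(1).
\]
In case (b), take $q=1$ and $K=n-km$. With $\rho=n/k\in[2m+2,6m]$, the coefficient is
\[
\frac\rho{(\rho-m)^2}+o(1)\le\frac{2m+2}{(m+2)^2}+o(1)\le\frac49+o(1).
\]

In both cases we eventually have $e(H-T)\le b(T)/2$. Lemma~\ref{lem:ore} gives the first assertion. The second follows from $\bar e(H)\ge\binom Nk-e(H-T)+b(T)$.
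\end{proof}

Two observations turn counterexamples into admissible sequences. Let $\bar d(v)$ be the number of non-edges containing $v$. The condition $\sigma_k(H)>kD(n,k,s)$ is equivalent to
\begin{equation}\label{eq:co}
\sum_{v\in e}\bar d(v)<k\binom{N-1}{k-1}\qquad\text{for every non-edge }e.
\end{equation}
As in~\cite{BPR}, sum \eqref{eq:co} over all non-edges and use $\sum_v\bar d(v)^2\ge(k\bar e(H))^2/n$. For $n\ge ks$, this gives
\begin{equation}\label{eq:count}
\bar e(H)<\frac nN\binom Nk\le\frac k{k-1}\binom Nk .
\end{equation}

The second observation is the device of adding universal vertices, used in \cite{GKLY,WX}. Suppose that $0<\eps\le1$, $s\ge2$, $n\ge(1+\eps)ks$ and $\nu(H)<s$. Let $j\ge0$ be the largest integer with $n+j\ge(1+\eps)k(s+j)$. Add $j$ vertices, declare every $k$-set meeting them an edge, and replace $(n,s)$ by $(n+j,s+j)$. We call this \emph{padding}. It preserves $N$, the set of non-edges, condition \eqref{eq:co} and the inequality $\nu(H)<s$. By the choice of $j$, the new parameters satisfy
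\[
(1+\eps)k(m+1)\le n\le2k(m+2)\le6km .
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps\le1$, and the case $s=1$ is trivial. If no $C$ works, there is a sequence of counterexamples with $n\ge(1+\eps)ks$ and $n/k\to\infty$. Eventually $n-ks+1\ge k$, so the maximum in Theorem~\ref{thm:GKLY} equals $kD(n,k,s)$. By that theorem, no value of $k$ occurs infinitely often. Hence $k\to\infty$.

After padding we have $m\ge n/(6k)\to\infty$. By \eqref{eq:count}, the padded sequence is admissible. All its members satisfy \eqref{eq:co}, contrary to Theorem~\ref{thm:key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alls}]
(i) If no $k_0$ works, there are counterexamples with $n\ge2ks$ and $k\to\infty$. Pad them with $\eps=1$, and pass to a subsequence along which $m$ is constant or tends to infinity. By \eqref{eq:count} this sequence is admissible, which contradicts Theorem~\ref{thm:key}.

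(ii) For $k\le12$ this follows from Theorem~\ref{thm:BPR}, so let $k\ge13$. Suppose that $\nu(H)\le m$, where $n\ge36km$, and let $T$ be optimal. Lemma~\ref{lem:degree} gives $\Delta(T)\le1/36$. Take $K=6k$ and
\[
q=\Bigl\lfloor\frac{n-km}{6k}\Bigr\rfloor\ge\frac{n-km-6k}{6k}\ge\frac{29n}{216k}.
\]
By Lemma~\ref{lem:local},
\[
e(H-T)\le\frac{216}{29}\Bigl(\frac16+\frac16\Bigr)^2b(T)=\frac{24}{29}\,b(T)\le\frac{35}{36}\cdot\frac{12}{13}\,b(T).
\]
Lemma~\ref{lem:ore} with $\delta=1/36$ now gives $\sigma_k(H)\le kD(n,k,s)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EMC}]
Again we may assume that $\eps\le1$ and $s\ge2$. Suppose that there are counterexamples with $n\ge(1+\eps)ks$ and $n/k\to\infty$. If some value of $k$ occurs infinitely often, then along a subsequence with this $k$, either $s$ is constant or $s\to\infty$. These possibilities contradict Theorems~\ref{thm:Frankl} and~\ref{thm:CSW}, respectively. Hence $k\to\infty$.

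Every counterexample has $\bar e(H)<\binom Nk$, and padding preserves this inequality. The padded sequence has $m\to\infty$ and is admissible. This contradicts Theorem~\ref{thm:key}.
\end{proof}

\section*{Declaration of the use of AI}
The arguments and the text of this paper were produced by an AI system.

\begin{thebibliography}{99}\small
\bibitem{AFHRRS} N. Alon, P. Frankl, H. Huang, V. R\"odl, A. Ruci\'nski and B. Sudakov, Large matchings in uniform hypergraphs and the conjectures of Erd\H os and Samuels, \emph{J. Combin. Theory Ser. A} 119 (2012), 1200--1215.
\bibitem{BPR} J. Balogh, C. Palmer and G. Raeisi, Matchings in hypergraphs via Ore-degree conditions, arXiv:2603.06415.
\bibitem{BDE} B. Bollob\'as, D. E. Daykin and P. Erd\H os, Sets of independent edges of a hypergraph, \emph{Quart. J. Math. Oxford} 27 (1976), 25--32.
\bibitem{CLZ} M. Cao, H. Liu and H. Zhang, A near-optimal linear range for the Erd\H os matching conjecture, arXiv:2608.19118.
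\bibitem{CSW} C. Chi, S. Sun and Y. Wang, A proof of the Erd\H os matching conjecture for large matchings via sharp tail probability for sums of i.i.d.\ nonnegative random variables, arXiv:2610.16203.
\bibitem{EKL} D. Ellis, N. Keller and N. Lifshitz, Stability versions of Erd\H os--Ko--Rado type theorems, via isoperimetry, arXiv:1604.02160.
\bibitem{Erdos} P. Erd\H os, A problem on independent $r$-tuples, \emph{Ann. Univ. Sci. Budapest.} 8 (1965), 93--95.
\bibitem{Shift} P. Frankl, The shifting technique in extremal set theory, in \emph{Surveys in Combinatorics 1987}, Cambridge Univ. Press, 81--110.
\bibitem{Frankl} P. Frankl, Improved bounds for Erd\H os' matching conjecture, \emph{J. Combin. Theory Ser. A} 120 (2013), 1068--1072.
\bibitem{FK} P. Frankl and A. Kupavskii, The Erd\H os matching conjecture and concentration inequalities, \emph{J. Combin. Theory Ser. B} 157 (2022), 366--400.
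\bibitem{Fu} W. Fu, Y. Han, G. Wang, J. Yan, P. Zhang and Z. Zhou, Sharp small-deviation inequalities for sums of independent nonnegative random variables, arXiv:2607.23980.
\bibitem{Grimmett} G. Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.
\bibitem{GKLY} M. Guo, T. Kan, H. Lu and F. Yuan, Ore-degree conditions for hypergraph matchings, arXiv:2610.41787.
\bibitem{Hoeffding} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.
\bibitem{HLS} H. Huang, P.-S. Loh and B. Sudakov, The size of a hypergraph and its matching number, \emph{Combin. Probab. Comput.} 21 (2012), 442--450.
\bibitem{HZ} H. Huang and Y. Zhao, Degree versions of the Erd\H os--Ko--Rado theorem and Erd\H os hypergraph matching conjecture, \emph{J. Combin. Theory Ser. A} 150 (2017), 233--247.
\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer, Hypercontractivity for global functions and sharp thresholds, \emph{J. Amer. Math. Soc.} 37 (2024), 245--279.
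\bibitem{KL} P. Keevash and E. Long, Stability for vertex isoperimetry in the cube, arXiv:1807.09618.
\bibitem{Lovasz} L. Lov\'asz, On the Shannon capacity of a graph, \emph{IEEE Trans. Inform. Theory} 25 (1979), 1--7.
\bibitem{Mishra} T. K. Mishra, Erd\H os Matching (Conjecture) Theorem, arXiv:2602.01471.
\bibitem{WX} L. Wei and K. Xu, Ore-degree conditions for matchings in uniform hypergraphs, arXiv:2611.09064.
\bibitem{ZCL} H. Zhang, M. Cao and M. Lu, On degree bounds of $k$-uniform hypergraphs with bounded matching number, arXiv:2605.21208.
\end{thebibliography}
\end{document}
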